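\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\ft}{\mathfrak t}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Orbifold Regularity for Non-collapsed Limits of Four-Dimensional Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

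\begin{document}

\begin{abstract}
We prove that a non-collapsed limit of closed four-dimensional Ricci flows is a smooth orbifold Ricci flow outside a closed set made up of cylindrical singularities and countably many other points. In particular, almost every time-slice of the limit is a smooth orbifold, along which the flow is smooth. The proof rests on a convexity theorem: when a Ricci flow is close to a flat cone $\R^4/\Gamma$, the size of the Ricci-flat ALE space at the vertex is asymptotically a convex function of time. We also show that flat cones are unique as backward tangent flows.
\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

Singularities of Hamilton's Ricci flow \cite{Ham} are studied by passing to limits of rescaled flows. In dimension three these limits are smooth, by the work of Perelman \cite{Per}. In dimension four they need not be: the Eguchi--Hanson metric converges under rescaling to the static flow on $\R^4/\mathbb Z_2$. Bamler \cite{Bam1,Bam2,Bam3} showed that non-collapsed limits exist in all dimensions and are smooth away from a set of parabolic codimension four. Later work has refined the estimates on this set. Fluck and Hallgren \cite{FH} proved an $\epsilon$-regularity theorem near flat cones for flows which are K\"ahler or four-dimensional, and derived sharp volume bounds in the K\"ahler case under a finite energy condition. Fang and Li \cite{FL1,FL2} proved that in dimension four the singular set is rectifiable with locally finite measure. They also showed that all but countably many of its points have a tangent flow which is a quotient of a cylinder or a flat cone.

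These results do not describe the flow near a flat cone singularity. For Einstein four-manifolds the description is classical: non-collapsed limits are smooth orbifolds \cite{And,BKN,Tian}. Orbifold time-slices are also part of Bamler's conjectural picture of four-dimensional Ricci flow through singularities \cite{Bam4}. Rectifiability, however, allows a very different behavior. A flat cone singularity could be present at a Cantor set of times of positive measure, and be resolved by a small ALE space in each gap. The main goal of this article is to prove the orbifold theorem for Ricci flow, which excludes this. The definitions are given in Section \ref{sec:prelim}.

\begin{Theorem}\label{thm:main}
Let $Z$ be a non-collapsed limit of closed four-dimensional Ricci flows. There is a closed set $\mathcal S_{\rm ess}\subseteq Z$, consisting of cylindrical points and countably many other points, such that $Z\setminus\mathcal S_{\rm ess}$ is a smooth orbifold Ricci flow. Moreover, for each nontrivial finite group $\Gamma\subset O(4)$ acting freely on $S^3$:
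\begin{enumerate}
\item if one tangent flow at $z\in Z$ is $\R^4/\Gamma$ at negative times, then so is every tangent flow at $z$;
\item the points of this type which are not orbifold points form a discrete set.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:main}
For almost every $t$, the time-slice $Z_t$ is a smooth orbifold with isolated singularities, and $Z$ is a smooth orbifold Ricci flow in a neighborhood of $Z_t$. For each compact $Z'\subseteq Z$, the times at which $Z'$ meets $\mathcal S_{\rm ess}$ form a compact set of measure zero. If the approximating flows have uniformly bounded scalar curvature, then $\mathcal S_{\rm ess}$ is countable.
\end{Corollary}

\begin{Remark}
Theorem \ref{thm:main} assumes no bound on curvature, energy or topology. It implies that the curvature is locally bounded on $Z\setminus \mathcal S_{\rm ess}$, and that the singular set there consists of world-lines. Assertion (1) was previously known at almost every point \cite{FL2}. We do not exclude the discrete set in (2), and our argument is restricted to dimension four.
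\end{Remark}

The key to Theorem \ref{thm:main} is the following statement about smooth flows. Roughly speaking, a neck sequence is a sequence of flows on $[-1,1]$ which look like $\R^4/\Gamma$ at all scales much larger than $\rho_i\to0$. The invariant $m(\B)\geq0$ is a negative multiple of the renormalized volume of Biquard and Hein \cite{BH}. It has the dimension of a volume and vanishes only for the flat cone.

\begin{Theorem}\label{thm:convex}
Consider a neck sequence with modulus $\Psi$. For any $t_i\to t\in(-1,1)$, the flows rescaled by $\rho_i^{-1}$ about the centers $x_{i,t_i}$ subconverge to a static Ricci-flat ALE orbifold $\B$, and $m(\B)\leq C(\Gamma,Y,\Psi)$. There are functions $m_i$ on $(-1,1)$ with $m_i(t_i)\to m(\B)$ along every such subsequence, and every weak limit of $(m_i)$ is convex. If $m_i$ converges weakly to zero, then every such $\B$ is the flat cone.
\end{Theorem}

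\begin{Remark}
We list the closest earlier work. For flows with bounded scalar curvature, Bamler--Zhang \cite{BZ} and Simon \cite{Sim} obtained a $C^0$ orbifold at the final time. The recent preprints \cite{OAI} extend such flows smoothly, by means of an elliptic inequality on trees of ALE spaces. The motion of ALE bubbles under Ricci flow was studied through gluing constructions in \cite{BK,DO2}, and through a version of Perelman's $\lambda$-functional in \cite{DO1}. Huang and Ozuch \cite{HO} formulated the elliptic counterpart of Theorem \ref{thm:main}, for limits of Einstein five-manifolds, as a conjecture. They proved that singular curves in such limits are removable away from a nowhere dense set, and their isolation theorem for spherical orbifolds is the Einstein analogue of Proposition \ref{prop:gap}. We use none of these results. In particular, we need no information on deformations of ALE spaces or on bubble trees.
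\end{Remark}

We now outline the proof. Formally, $m''=8\int|Rc|^2$, where the integral is taken over the bubble. A nonnegative convex function with two zeros vanishes between them, so a bubble cannot open and close again. The difficulty is that $m$ has size $\rho^4$, and $\rho$ may be arbitrarily small compared with the curvature of the surrounding flow. We therefore compare the flow with a smooth orbifold flow $g_o$ having the same boundary values, and show that the difference is $O(\rho^4)$ as a distribution. Linear theory alone gives less than $\rho^2$. The missing two orders come from the Bianchi identity and an $L^2$ bound for the Ricci tensor near the bubble. After division by $\rho^4$, the scalar curvature converges to a solution of the heat equation with a nonnegative source at the vertex. This source is a positive multiple of $m''$.

The article is organized as follows. Section \ref{sec:prelim} fixes notation and collects known results. Section \ref{sec:gap} proves a gap theorem for flat cones. Section \ref{sec:model} constructs $g_o$, and Section \ref{sec:sharp} estimates the difference of the two flows. Theorem \ref{thm:convex} is proved in Section \ref{sec:convex}, and Theorem \ref{thm:main} and Corollary \ref{cor:main} in Section \ref{sec:structure}.

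\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{Notation}
We fix $\Gamma$ as in Theorem \ref{thm:main}, and write $\C=\R^4/\Gamma$, $r=|x|$ and $\N_\Gamma=-\log|\Gamma|$. The Euclidean metric is $g_E$. Tensors on $\C$ are regarded as $\Gamma$-invariant tensors on $\R^4$, and integrals are taken over the quotient. Since $\Gamma$ fixes no nonzero vector, a smooth invariant vector field vanishes at the origin, and so does the gradient of a smooth invariant function. On a Ricci flow, $D_t$ is the derivative along world-lines, $\Box=D_t-\Delta$ and $\Box^*=-D_t-\Delta+R$. Constants may change from line to line.

\subsection{Limits of Ricci Flows}
We use the framework of \cite{FL1}, which assembles the $\mathbb F$-limits of \cite{Bam2} into one metric space. Our closed flows are connected and four-dimensional, and their pointed Nash entropy satisfies $\N_x(\tau)\geq-Y$ at all spacetime points $x$ and all admissible $\tau$. The conjugate heat kernels $\nu_x$ define a distance $d^*$ on spacetime, whose balls $B^*$ are comparable to Bamler's $P^*$-balls. A sequence of such flows on a common time interval subconverges in the pointed Gromov--Hausdorff sense to a space $(Z,d^*)$ with a time function $\ft$. A \emph{non-collapsed limit} is the part of such a space lying over the interior of the time interval. We use the following facts.

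\begin{enumerate}
\item[(F1)] \cite{Bam1,Bam3,FL1} The space $Z$ is locally compact and separable. It has an open dense regular part, which is a Ricci flow spacetime, and there the metrics and heat kernels converge smoothly. A point is determined by its conjugate heat kernel. The entropy $\N_x(\tau)$ is non-increasing in $\tau$ and continuous under convergence. Blow-ups of non-collapsed limits are again non-collapsed limits. Time-slices of a ball $B^*(x,s)$ have volume at most $Cs^4$.

\item[(F2)] \cite[Theorems 2.18 and 2.46]{Bam3} If $\N_x$ is constant on $(0,\infty)$, as it is at the base point of a tangent flow, then the metric flow based at $x$ is generated by a shrinking soliton on a smooth orbifold with isolated singularities. If this soliton is $\C$, then the whole part of the limit space before time $\ft(x)$ is the static flow on $\C$ (\cite[Section 7]{FL1}; see also \cite[Lemmas 4.1 and 4.2]{FH}).

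\item[(F3)] \cite[Theorems 2.16 and 2.46]{Bam3} If $\iint|Rc|^2d\nu_{x_i}dt\to0$ over compact time intervals along a blow-up sequence, then the limiting metric flow is static, on a Ricci-flat orbifold with isolated singularities.

\item[(F4)] \cite{FL2} Call a point \emph{cylindrical} if it has a tangent flow which is a finite quotient of a shrinking round cylinder. Call it \emph{flat of type $\Gamma$} if it has a tangent flow which at negative times is the static flow on $\C$, based at the vertex. All but countably many singular points of $Z$ are cylindrical or flat. The times of the cylindrical points form a set of measure zero.
\end{enumerate}

A point of $Z$ is an \emph{orbifold point} if it is regular, or if it has a neighborhood of the following kind. The neighborhood is identified, by a time-preserving homeomorphism, with $(B/\Gamma)\times I$, where $B\subset\R^4$ is a ball about $0$. Away from $\{0\}\times I$, this identification is an isomorphism of Ricci flow spacetimes with the quotient of a smooth $\Gamma$-invariant Ricci flow on $B\times I$. We define $\mathcal S_{\rm ess}$ to be the complement of the open set of orbifold points.

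\subsection{Flat Points and Necks}

\begin{Definition}
A point $x$ of a closed flow or of a limit is \emph{$(\epsilon,s)$-flat} if the following holds after rescaling so that $s=1$ and $\ft(x)=0$. There is a time-preserving embedding of $\{\epsilon\leq r\leq\epsilon^{-1}\}\times[-\epsilon^{-1},-\epsilon]\subset\C\times\R$ into the regular part, under which the metric, $D_t$ and $\nu_x$ are $\epsilon$-close in $C^{\lfloor1/\epsilon\rfloor}$ to $g_E$, $\partial_t$ and the conjugate heat kernel of the vertex. For $\epsilon\geq1$ the condition is void.
\end{Definition}

By (F1) and (F2), points $x_i$ are $(\epsilon_i,1)$-flat for some $\epsilon_i\to0$ exactly when the flows converge to the static cone before time $\ft(x_i)$, with $x_i$ tending to the vertex. In that case $\N_{x_i}(\tau)\to\N_\Gamma$ for all $\tau$.

\begin{Lemma}\label{lem:core}
The following hold if $\epsilon$ is small.
\begin{enumerate}
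\item Let $x$ be an $(\epsilon,s)$-flat point of a closed flow, and let $\ft(x)-t\in[s^2,10s^2]$. The image of $\{r=s\}$ at time $t$ separates the manifold. Its inner side lies in $B^*(x,Cs)$, and so has volume at most $Cs^4$. Every point within $d^*$-distance $s/C$ of this inner side lies inside the image of $\{r=2s\}$ in its own time-slice.
\item If $x$ and $x'$ are both $(\epsilon,s)$-flat, where $s=d^*(x,x')$, then $s^2\leq C|\ft(x)-\ft(x')|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $s=1$, and argue by contradiction with $\epsilon\to0$. By (F2), every bounded sequence of paths in the relevant time-slices subconverges to a connected subset of a time-slice of the cone. The convergence is smooth near the spheres $\{r=\text{const}\}$, so a path whose limit crosses such a sphere must itself cross the image of that sphere. Hence the inner side consists of the points converging into $\{r\leq1\}$, which gives (1). If (2) failed, the limit would contain two points at distance one with the same time. Both would have the conjugate heat kernel of the vertex, contradicting (F1).
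\end{proof}

\begin{Definition}\label{def:neck}
Fix $A<\infty$. An \emph{$(\epsilon,\rho)$-neck} is a closed flow with \emph{centers} $x_t$, $t\in[-1,1]$, such that
\[
|\ft(x_t)-t|\leq\rho^2,\qquad d^*(x_t,x_{t'})\leq A\big(|t-t'|^{1/2}+\rho\big),
\]
and each $x_t$ is $(\epsilon,s)$-flat for all $s\in[\rho,1]$. Let $\Psi$ be non-decreasing with $\Psi(0+)=0$. A \emph{neck sequence with modulus $\Psi$} is a sequence of flows with $\rho_i,\epsilon_i\to0$ and centers $x_{i,t}$ satisfying the same two inequalities, such that $x_{i,t}$ is $(\Psi(\rho_i/s)+\epsilon_i,s)$-flat for all $s\in[\rho_i,1]$. We regard $A$ as part of the modulus.
\end{Definition}

The flows in a neck sequence exist for arbitrarily long times in the past, so $R\geq-o(1)$ on $[-1,1]$.

\subsection{ALE Orbifolds}
By an \emph{ALE orbifold} we mean a complete Ricci-flat orbifold $\B$ with isolated singularities and one end, on which there is a chart to $\C$ with $h=g-g_E=O(r^{-5/2})$. Here and below such bounds include the corresponding bounds on derivatives. There is a function $w=r^2/2+O(r^{-1/2})$ with $\Delta w=4$, and we set
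\[
m(\B)=\int_\B|\nabla^2w-g|^2\,dg.
\]
This is independent of the chart, because harmonic functions on $\B$ of subquadratic growth are constant. If $m(\B)=0$, then $\B$ is a cone and hence equals $\C$. If $\B$ is flat on an open set, then it is flat by analyticity, and again $\B=\C$.

For a compactly supported radial cutoff $\zeta$ equal to one near the origin, define on $\R^4$
\begin{equation}\label{eq:kappa}
\kappa_\zeta=\tfrac12\zeta g_E+\tfrac1{12}(\nabla^2-g_E\Delta)(r^2\zeta).
\end{equation}
This tensor vanishes near the origin, and $\dv\kappa_\zeta=\frac12\nabla\zeta$. The next lemma is a form of the theorem of Biquard and Hein \cite{BH}. We give the proof, since we need it for orbifolds.

\begin{Lemma}\label{lem:BH}
Let $\zeta_s=\zeta(\cdot/s)$, extended by one over the compact part of $\B$. Then
\[
\lim_{s\to\infty}\Big(\int_\B\zeta_s\,dg-\int_\C\zeta_s\,dx-\int_\C\langle h,\kappa_{\zeta_s}\rangle\,dx\Big)=-\tfrac1{12}m(\B).
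\]
\end{Lemma}

\begin{proof}
Changing the chart by a vector field $O(r^{-3/2})$ changes the expression by $O(s^{-1})$, because $\dv\kappa_\zeta=\frac12\nabla\zeta$. So we may assume $w=r^2/2$ on the end. Let $v=|S^3/\Gamma|$. The function $e=|\nabla w|^2-2w$ tends to zero at infinity, and $\Delta e=2|\nabla^2w-g|^2=O(r^{-5})$. Thus $e=-cr^{-2}+o(r^{-2})$, where $vc=m(\B)$.

Let $\alpha(r)$ and $\beta(r)$ be the spherical means of $h(\partial_r,\partial_r)$ and of the tangential trace of $h$. Then $\alpha=cr^{-4}+o(r^{-4})$. Averaging $\Delta w=4$ gives $r(\beta-\alpha)'=8\alpha+O(r^{-5})$, so $\beta=-cr^{-4}+o(r^{-4})$. By the divergence theorem,
\[
4\,|\{w\leq r^2/2\}|=vr^4\big(1+\tfrac12(\beta-\alpha)\big)+o(1)=vr^4-vc+o(1).
\]
So the difference of the first two integrals tends to $-vc/4$. The radial eigenvalue of $\kappa_\zeta$ is $-\frac14r\zeta'$, and the tangential one is $-\frac12r\zeta'-\frac1{12}r^2\zeta''$. So the third integral tends to $vc\int(\frac14\zeta'+\frac1{12}r\zeta'')\,dr=-vc/6$.
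\end{proof}

\section{A Gap Theorem for Flat Cones}\label{sec:gap}

\begin{Proposition}\label{prop:gap}
There is $\epsilon_1>0$ with the following property. If a point $x$ of an ancient non-collapsed limit is $(2\epsilon_1,1)$-flat and has constant entropy $\N_x\geq\N_\Gamma$, then its soliton is $\C$.
\end{Proposition}

\begin{proof}
Otherwise there are solitons $X_i\neq\C$ converging to $\C$. Normalize them by $Rc+\nabla^2f=\frac12g$ and $R+|\nabla f|^2=f$. Then $R\geq0$, $f$ is proper \cite{CZ}, and
\[
\int e^{-f}=(4\pi)^2e^{\N_x}\geq v:=16\pi^2/|\Gamma|.
\]
On $\C$ we have $f=r^2/4$, and $f$ pushes the volume forward to $vs\,ds$. We use the identities
\[
\Delta_ff=2-f,\quad\nabla R=2Rc(\nabla f),\quad\Delta_fR=R-2|Rc|^2,\quad\Delta_fRc=Rc+Rm*Rc.
\]
Define $\varepsilon$ by $v\varepsilon=\int Re^{-f}=2\int|Rc|^2e^{-f}$. If $\varepsilon=0$, then $X_i$ is a flat cone close to $\C$, and so equals $\C$. Thus $\varepsilon>0$.

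Since $R\leq f$ and $|\nabla\sqrt f|\leq\frac12$, non-collapsing shows that a point with $f=s>0$ lies in a ball of definite weighted volume on which $f$ is comparable to $s$. The weighted volumes converge, so each set $\{s\leq f\leq s'\}$ lies in the region of smooth convergence for large $i$. Fix a large $L$. Pseudolocality \cite[Theorem 10.3]{Per}, applied to the approximating flows, bounds the curvature by $C/L$ along the world-lines starting on $\{f=L\}$ at time $-1$, up to time $0$. By self-similarity, $|Rm|\leq C/f$ on $\{f\geq L\}$.

\emph{Step 1: the Ricci tensor.} The tensors $Rc/\sqrt\varepsilon$ subconverge smoothly on $\C\setminus\{0\}$ to a solution of $\Delta_fk=k$ in $L^2(e^{-f})$. In dimension four a point is removable for $L^2$ solutions, so integration by parts gives $k=0$. On $\{f\geq L\}$ we have $\Delta_f|Rc|\geq0$, and $Rc$ tends to zero at infinity. Therefore $Rc=o(\sqrt\varepsilon)$ uniformly on $\{f\geq s\}$ for each $s>0$, and in $C^\infty$ on compact annuli. In dimension four, $Rm$ is determined by $Rc$ and by $Rm(\nabla f,\cdot,\cdot,\cdot)$, and the latter is a linear expression in $\nabla Rc$ (compare \cite{MW}). So also $Rm=o(\sqrt\varepsilon)$ on compact annuli.

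\emph{Step 2: the scalar curvature.} The functions $R/\varepsilon$ are bounded in $L^1(e^{-f})$. By Step 1, they subconverge smoothly on $\C\setminus\{0\}$ to a nonnegative solution of $\Delta_f\varphi=\varphi$. By the maximum principle they are uniformly bounded on $\{f\geq L\}$. The function $1/f$ is a solution on $\C\setminus\{0\}$, and there is no nonzero bounded entire solution. So B\^ocher's theorem gives $\varphi=c/f$. Multiplying the equation for $R$ by $f$ and integrating, we get
\[
\int fRe^{-f}=\int Re^{-f}+\int f|Rc|^2e^{-f}=v\varepsilon+o(\varepsilon).
\]
Hence $c=1$. Since $\int_\C f^{-1}e^{-f}=v$, no part of $\int(R/\varepsilon)e^{-f}$ concentrates at the vertex. In particular $\varepsilon\to0$.

\emph{Step 3: level sets.} Let $\Sigma=\{f=s\}$ with $s\in[1,2]$, and let $\mathbf n$ be its unit normal. Up to errors $o(\varepsilon)$,
\[
R=\frac\varepsilon s,\qquad|\nabla f|^2=s-\frac\varepsilon s,\qquad Rc(\mathbf n,\mathbf n)=-\frac{\varepsilon}{2s^2}.
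\]
The second fundamental form is $|\nabla f|^{-1}(\frac12g-Rc)$, and $|Rc|^2=o(\varepsilon)$. The Gauss equation gives
\[
R_\Sigma=\frac3{2s}+\varepsilon\Big(\frac1s-\frac1{s^2}+\frac1{2s^3}\Big)+o(\varepsilon).
\]
By Step 1, the curvature of $\Sigma$ is constant up to $o(\sqrt\varepsilon)$ in $C^2$. The round metric is a nondegenerate Einstein metric modulo diffeomorphisms, so $\Sigma$ is $o(\sqrt\varepsilon)$-close to a round $S^3/\Gamma$. The round metric is a critical point of $|\Sigma|^{-1/3}\int R_\Sigma$, so this quantity has its round value up to $o(\varepsilon)$. It follows that
\[
|\Sigma|=vs^{3/2}\Big(1-\varepsilon\big(1-\tfrac1s+\tfrac1{2s^2}\big)\Big)+o(\varepsilon),\qquad\int_\Sigma|\nabla f|^{-1}=v\big(s-\varepsilon(s-1)\big)+o(\varepsilon).
\]

\emph{Step 4: the entropy.} Choose $\zeta\in C_c^\infty(1,2)$ with $\int s\zeta\,ds=1$. Put $\psi(s)=s^{-2}\int_0^ss'(e^{-s'}-\zeta(s'))\,ds'$. Then $\psi$ is smooth on $[0,\infty)$ and decays exponentially, and
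\[
e^{-s}=\zeta+2\psi+s\psi',\qquad\psi(0)=\tfrac12,\qquad\int_0^\infty\psi=1-\int\zeta.
\]
Integrating $\dv(\psi(f)\nabla f)$ and using Steps 2 and 3, we find
\begin{align*}
\int e^{-f}&=\int\zeta(f)+\int R\,(\psi+\psi')(f)\\
&=v\Big(1-\varepsilon+\varepsilon\int\zeta\Big)+v\varepsilon\Big(\frac12-\int\zeta\Big)+o(\varepsilon)=v\Big(1-\frac\varepsilon2\Big)+o(\varepsilon).
\end{align*}
This is less than $v$ for large $i$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:neck}
There are $\delta_0>0$ and a modulus $\Psi$ with the following property. If $x$ is $(\epsilon,s_0)$-flat and $\N_x(\rho^2)\leq\N_\Gamma+\delta_0$, then $x$ is $(\Psi(\rho/s)+\Psi(\epsilon),s)$-flat for every $s\in[\rho,s_0]$.
\end{Lemma}

\begin{proof}
Choose $\epsilon_2$ so that an $(\epsilon_2,s)$-flat point is $(\epsilon_1,s')$-flat for all $s'\in[s/2,s]$. By compactness and Proposition \ref{prop:gap}, there is $\delta_0$ such that an $(\epsilon_1,s)$-flat point with $|\N_x-\N_\Gamma|\leq\delta_0$ on $[\delta_0s^2,s^2/\delta_0]$ is $(\epsilon_2,s)$-flat.

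Now consider a sequence with $\epsilon\to0$ and $\rho/s\to0$. We have $\N_x(\Lambda s_0^2)\to\N_\Gamma$ for each $\Lambda$. By downward induction on scales, $x$ is $(\epsilon_1,s')$-flat for all $s'\in[\delta_0^{-1/2}\rho,s_0]$. By monotonicity, there are scales $\rho\ll s'\ll s$ about which the entropy is asymptotically constant. Proposition \ref{prop:gap} applies to the limit at these scales, so $\N_x(s'^2)\to\N_\Gamma$. The entropy is therefore asymptotically constant about the scale $s$ as well. By Proposition \ref{prop:gap} again, the limit at that scale is $\C$.
\end{proof}

\section{Comparison with a Smooth Flow}\label{sec:model}

For a small constant $\theta>0$, put
\[
\ell(t)=\theta\sqrt{1-t^2},\qquad\Omega=\{(x,t):r\leq\ell(t),\ \ell(t)\geq\rho/2\},\qquad\sigma=(r^2+\rho^2)^{1/2}.
\]
Fix a large integer $K$, say $K=40$. We write $F=O(w)$ if the scale-invariant parabolic $C^{K,1/2}$ norm of $F$, on the parabolic ball of radius $\sigma/10$ about each point, is at most $Cw$. Expressions involving derivatives of the unknowns are measured with correspondingly fewer derivatives. If $\sigma$ is replaced by $\ell$, we say that the bound holds \emph{at scale $\ell$}. We write $\iint$ for spacetime integrals.

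For a family of metrics on $\Omega$, the Ricci--DeTurck operator is
\[
\cP(g)=\partial_tg+2Rc_g-L_Wg=\partial_tg-g^{ab}\partial_a\partial_bg+\partial g*\partial g,\qquad W=-\Delta_gx.
\]
A Ricci flow written in caloric coordinates, meaning $\Box x=0$, solves $\cP(g)=0$. In such coordinates
\begin{equation}\label{eq:caloric}
D_t=\partial_t-W\cdot\partial,\qquad\Box=\partial_t-g^{ab}\partial_a\partial_b.
\end{equation}

\begin{Lemma}\label{lem:linear}
Let $\rho_*=\rho+\lambda\ell$ with $\lambda\in[0,1]$, and measure norms using $\sigma_*=(r^2+\rho_*^2)^{1/2}$. Let $w=\sigma_*^{-\beta}e^{\varphi(t)}$, where $\beta\in\{\frac12,\frac32\}$ and $|\varphi'|\leq50\theta^2\ell^{-2}$. Consider a system $L=\partial_t-\Delta_{g_E}+a\partial^2+b\partial+c$ with $a,\sigma_*b,\sigma_*^2c=O(\delta)$. Suppose $\theta$ and $\delta$ are small, and that $F=O(w\sigma_*^{-2})$ vanishes near the initial time. Then the solution of $Lv=F$ with zero data on the parabolic boundary satisfies $v=O(w)$, with two more derivatives and with constants independent of $\rho$ and $\lambda$. The same holds with time reversed.
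\end{Lemma}

\begin{proof}
We have $\Delta\sigma_*^{-\beta}\leq-\beta(2-\beta)\sigma_*^{-\beta-2}$, $|\partial_t\log w|\leq C\theta^2\ell^{-2}$ and $\sigma_*\leq4\ell$. So $(\partial_t-\Delta)w\geq\frac12\sigma_*^{-2}w$ for small $\theta$. The maximum principle and Schauder estimates give the result for the heat operator. The general case follows by perturbation.
\end{proof}

We fix $\theta$ from now on. For $\lambda=1$ the lemma gives estimates at scale $\ell$. With $\varsigma=\operatorname{artanh}t$, the admissible factors $e^\varphi$ include $\ell^{\pm5}e^{\pm20|\varsigma-\varsigma_0|}$.

\begin{Proposition}\label{prop:model}
For each small $\delta>0$ there is $\epsilon>0$ such that every $(\epsilon,\rho)$-neck determines $\Gamma$-invariant families of metrics $\hat g$ and $g_o$ on $\Omega$ with the following properties.
\begin{enumerate}
\item On $\{r\geq3\rho\}$, $\hat g$ is the given flow, written in caloric coordinates on a region around the centers.
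\item $\cP(g_o)=0$, and $g_o-g_E=O(\delta)$ at scale $\ell$.
\item $h=\hat g-g_o$ vanishes on the parabolic boundary, and $h=O(\delta(\rho/\sigma)^{3/2})$.
\item Suppose the necks belong to a neck sequence and $\ell(t_i)/\rho_i\to\infty$. Then $g_o\to g_E$ at scale $\ell$, on time intervals about $t_i$ of length any fixed multiple of $\ell(t_i)^2$ on which $\ell$ stays comparable to $\ell(t_i)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: a preliminary chart.} For a time-dependent chart, let $V$ be the velocity of the world-lines. The \emph{size} of the chart is the scale-invariant $C^{K+5}$ norm of $g-g_E$ and $rV$. We construct a chart on $\Omega\cap\{r\geq\rho\}$ whose size $\delta'$ tends to zero with $\epsilon$.

For dyadic $s$ let $I_s=\{\ell\geq s/4\}$. The centers supply charts of small size on the boxes $\{s/4\leq r\leq4s\}\times\{|t-t_0|\leq s^2\}$, for $t_0\in I_s$. By compactness and the bound on $d^*(x_t,x_{t'})$, two charts on overlapping boxes differ by an isometry of $\C$, up to a small error. Composing with these isometries and interpolating, one box after another, gives a chart on $\{s/4\leq r\leq4s\}\times I_s$ of small size $\epsilon(s)$.

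Up to a small error, the charts for $s$ and $2s$ differ by a path $A_s(t)$ of isometries of $\C$, with $|\partial_t^jA_s|\leq C(\epsilon(s)+\epsilon(2s))s^{-2j}$ for $j\geq1$. Extend $A_s$ to all times with the same bounds, and align the chart for $s$ by composing with the product of the $A_{s'}$, $s'\geq s$. The time derivatives of this product are bounded by geometric series, so the errors do not accumulate. Interpolating in $r$ gives the chart. Along a neck sequence, its local size tends to zero wherever $r/\rho\to\infty$.

\emph{Step 2: caloric coordinates.} Let $\rho_j=\rho+2^{-j}\ell$ until $\rho_j\leq2\rho$, and let the last $\rho_j$ be $\rho$. Let $\sigma_j=(r^2+\rho_j^2)^{1/2}$. Let $\chi_j$ be a cutoff which is $0$ for $r\leq\rho_j$ and $1$ for $r\geq2\rho_j$. In the chart of Step 1 define
\[
g_j=g_E+\chi_j(g-g_E),\qquad\Box_j=\partial_t+\chi_jV\cdot\partial-\Delta_{g_j}.
\]
The tensor $S_j=\partial_tg_j+L_{\chi_jV}g_j+2Rc(g_j)$ is supported in $\{r\leq2\rho_j\}$, and $S_j=O(\delta'\rho_j^{-2})$. Let $x_j$ solve $\Box_jx_j=0$ with $x_j=x$ on the parabolic boundary. Since $\Box_jx=O(\delta'/\sigma_j)$, Lemma \ref{lem:linear} gives
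\begin{equation}\label{eq:outer}
x_j-x=O\big(\delta'\ell^{3/2}\sigma_j^{-1/2}\big).
\end{equation}

We claim that, if $\delta'\ll\delta$, then $x_j$ is a coordinate system in which $g_j-g_E$ has norm at most $\delta$, measured using $\sigma_j$. This is trivial for $j=0$. Assume it for $j$. Then $x$ and $x_j$ are both almost isometric coordinates fixing the origin, and weighted norms in the two are equivalent. The function $\Box_{j+1}x_j=(\Box_{j+1}-\Box_j)x_j$ is $O(\delta'/\rho_j)$ and is supported in $\{r\leq2\rho_j\}$. Lemma \ref{lem:linear}, applied in the coordinates $x_j$, gives
\[
x_{j+1}-x_j=O\big(\delta'\rho_j^{3/2}\sigma_j^{-1/2}\big).
\]
So $x_{j+1}$ is a coordinate system, in which $g_{j+1}-g_E=O(\delta)$ and $\cP(g_{j+1})=S_{j+1}$.

We now improve this bound, working in the coordinates $x_{j+1}$. By \eqref{eq:outer}, $g_{j+1}-g_E=O(\delta')$ near the lateral boundary, and it vanishes near the initial time. Lemma \ref{lem:linear} and a contraction argument give a solution of $\cP(g_o)=0$ with the same boundary values, such that $g_o-g_E=O(\delta')$ at scale $\ell$. The difference $g_{j+1}-g_o$ solves a system as in Lemma \ref{lem:linear} with right-hand side $S_{j+1}$. So it is $O(\delta'(\rho_{j+1}/\sigma_{j+1})^{3/2})$. Hence $g_{j+1}-g_E=O(\delta')$, which closes the induction.

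Let $\hat g$ be the last $g_j$. This proves (1)--(3). For (4), repeat \eqref{eq:outer} and the estimate for $g_o$ with the weights multiplied by $\cosh(\varsigma-\varsigma_i)$, where $\varsigma_i=\operatorname{artanh}t_i$. By the last sentence of Step 1, the data tend to zero in these norms.
\end{proof}

\section{Sharp Estimates Near the Core}\label{sec:sharp}

In this section and the next we fix a neck sequence and drop the index $i$. We fix a small $\delta$, and multiply $\rho$ by a constant so that Proposition \ref{prop:model} applies. Constants depend only on $\Gamma$, $Y$ and the modulus once $i$ is large. Indeed, the arguments by contradiction below apply equally to diagonal sequences of neck sequences.

The \emph{core} is the inner side of $\{r=3\rho\}$ in the given flow. By Lemma \ref{lem:core}, its volume is at most $C\rho^4$. The measure $dg$ is that of the given flow, core included, and $dg_o$ lives on $\C$. Sets such as $\{r\leq\Lambda\rho\}$ in the given flow are understood to include the core.

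Let $\chi(r)$ be a cutoff which is $0$ for $r\leq6\rho$ and $1$ for $r\geq8\rho$. For an invariant function $\psi$, the function $\bar\psi=\chi\psi+(1-\chi)\psi(0,t)$ extends over the core, and $\bar\psi-\psi$ is $O(\rho^2)$. Define
\[
k=\begin{cases}Rc-Rc_o&\text{for }r\geq5\rho,\\Rc&\text{inside,}\end{cases}\qquad a=R-\bar R_o,\qquad k'=DRc_o(h),\qquad T=D\cP_o(h),
\]
where $D$ denotes linearization at $g_o$.

A \emph{box} is the set $P=\{r\leq2,\ |t|\leq2\}$ obtained after a time translation and a parabolic rescaling for which $\ell(0)\geq10$ and $\rho\leq10^{-2}$. It is \emph{maximal} if $\ell(0)=10$. When working in a box we measure all quantities, including $\rho$, in its units, and we put $\mu=\rho^4$.

\subsection{The Bianchi Identity}

\begin{Lemma}\label{lem:bianchi}
Suppose that $h=O(\omega)$ in a box, where $\omega=\min(1,\lambda\sigma^{-5/2})$ and $\lambda\geq\rho^{5/2}$. Put
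\[
\mathcal E=\iint_P\omega^2+\iint_{P\cap\{r\geq5\rho\}}\omega|k|.
\]
Then every invariant symmetric tensor $\psi$ with compact support in $P$ satisfies
\begin{equation}\label{eq:K}
\Big|\iint\langle k'-\chi k,\psi\rangle\,dg_o\,dt\Big|+\Big|\iint\langle T,\psi\rangle\,dg_o\,dt\Big|\leq C\mathcal E\|\psi\|_{C^{10}}.
\end{equation}
\end{Lemma}

\begin{proof}
Note that $\omega\geq1/C$ on $\{r\leq8\rho\}$. Taylor expansion of $Rc$ and $\cP$ gives $k'-\chi k=O(\omega^2\sigma^{-2})$ and $T=O(\omega^2\sigma^{-2})$. So \eqref{eq:K} holds if $\psi=O(r^2)$, and only the $1$-jet of $\psi$ along $\{r=0\}$ matters.

Let $B_g=\dv_g-\frac12d\tr_g$. Its adjoint is $B_o^*X=-\frac12(L_Xg_o-(\dv X)g_o)$. We can choose an invariant $X$, which is a quadratic polynomial in $x$ times a cutoff, so that $\psi-B_o^*X=O(r^2)$. Invariance gives $X=O(r)$. The linearized Bianchi identity is $B_ok'=-(DB_oh)Rc_o$. On the support of $\chi$ we also have $B_{\hat g}(Rc_o+k)=0$. Subtracting,
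\[
B_o(k'-\chi k)=-(1-\chi)(DB_oh)Rc_o-[B_o,\chi]k+\chi(B_{\hat g}-B_o)k+O(\omega^2\sigma^{-1}).
\]
Pair this with $X$, and integrate by parts to remove the derivative from $k$. Each term is at most $C\mathcal E$. This proves the first estimate.

For the second, let $\cL_g=\partial_t-L_W-\Delta_L$, where $\Delta_L$ is the Lichnerowicz Laplacian. Every family of metrics satisfies $\cL_gRc_g=DRc_g(\cP(g))$. Linearizing at $g_o$ gives $\cL_ok'+(D\cL_oh)Rc_o=DRc_o(T)$. On the support of $\chi$ we have $\cL_{\hat g}(Rc_o+k)=0$. Hence
\[
DRc_o(T)=\cL_o(k'-\chi k)+(1-\chi)(D\cL_oh)Rc_o+[\cL_o,\chi]k-\chi(\cL_{\hat g}-\cL_o)k+O(\omega^2\sigma^{-2}).
\]
Pair this with a compactly supported invariant tensor $\kappa=O(r^2)$. The first term is controlled by the first estimate. The others are at most $C\mathcal E$ after the derivatives are moved off $k$. So $|\iint\langle T,DRc_o^*\kappa\rangle|\leq C\mathcal E$.

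It remains to find $\kappa=O(r^2)$ with $DRc_o^*\kappa=\psi+O(r^2)$. We solve degree by degree, so it suffices to consider a constant metric. Up to trace reversal of $\kappa$, the operator $DRc^*$ is then the linearized Einstein tensor, which equals $-\frac12\Delta$ on divergence-free tensors. Every divergence-free polynomial tensor is the Laplacian of a divergence-free one. To see this, solve the Poisson equation, and correct the divergence by a diagonal harmonic tensor, using that each $\partial_a$ is onto on harmonic polynomials. Finally, an invariant tensor of degree at most one is divergence-free, because its divergence is an invariant vector. Averaging over $\Gamma$ gives $\kappa$.
\end{proof}

We will use the function $b=(1-4\rho/r)_+$ as a barrier. In any box, Proposition \ref{prop:model} gives $|W|\leq C\delta/r$ and $|R|\leq C+C\delta\rho^{3/2}r^{-7/2}$ on $\{r\geq3\rho\}$. Since $\Delta_{g_E}b\geq4\rho r^{-3}$ for $r\geq4\rho$, we obtain
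\begin{equation}\label{eq:barrier}
\Box^*b\leq Cb
\end{equation}
in the sense of distributions.

\begin{Lemma}\label{lem:decay}
We have $h=O((\rho/\sigma)^{5/2})$.
\end{Lemma}

\begin{proof}
By Schauder estimates it suffices to bound $N=\sup(\sigma/\rho)^{5/2}|h|$. Suppose $N\to\infty$, and rescale so that $\sigma=1$ at a point where the supremum is attained. By Proposition \ref{prop:model}(3), in the new units $\rho\to0$ and $\lambda:=N\rho^{5/2}\to0$. We have $h=O(\omega)$ with $\omega=\min(1,\lambda\sigma^{-5/2})$, and locally $\iint\omega^2\leq C\lambda^{8/5}$.

We first estimate $k$ locally. Let $r_1=\lambda^{2/9}$. Test $\Box(R+1)=2|Rc|^2$ with the product of $b$, a time cutoff, and a cutoff at radius $r_1$. Using \eqref{eq:barrier} and $0\leq R+1\leq C+C\omega\sigma^{-2}$, we get
\[
\iint_{5\rho\leq r\leq r_1}|Rc|^2\leq C\big(\lambda^{4/5}+r_1^2+\lambda r_1^{-5/2}\big)\leq C\lambda^{4/9}.
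\]
On $\{r\geq r_1\}$ the pointwise bound gives $\iint|k|^2\leq C\lambda^2r_1^{-5}=C\lambda^{8/9}$. Thus
\[
\mathcal E\leq C\lambda^{4/5+2/9}=C\lambda^{46/45}=o(\lambda).
\]

The tensors $h/\lambda$ subconverge in $L^1_{\rm loc}$, and smoothly away from $\{r=0\}$, to some $h_\infty\neq0$ with $|h_\infty|\leq r^{-5/2}$. By Proposition \ref{prop:model}(2) and (4), $g_o$ converges to a constant metric. Lemma \ref{lem:bianchi} then shows that $h_\infty$ solves the heat equation, also across $\{r=0\}$.

If $\ell\to\infty$ in the new units, then $h_\infty$ is an eternal solution on $\R^4$ which decays uniformly at spatial infinity, so it vanishes. Otherwise $h_\infty$ is defined on a limit of rescalings of $\Omega$. It vanishes on the lateral boundary and is bounded by $C\ell^{-5/2}$. Comparison with the barriers of Lemma \ref{lem:linear}, with a weight that grows faster toward the initial end, again gives $h_\infty=0$. This is a contradiction.
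\end{proof}

From now on $\omega=(\rho/\sigma)^{5/2}$, and $\omega=1$ on the core. Then $\int\omega^2\leq C\mu$ on each time-slice, and $|a|\leq C(|k|+\omega)$.

\subsection{A Conjugate Heat Flow}
The core may contain small regions of high curvature about which we know nothing. We handle them with a weight. Fix a maximal box and a time $t_2\in[1,\frac32]$. Extend the given flow from $\{r\leq1\}$ to a family of complete metrics, by cutting off $\hat g$ to $g_E$ and $W$ to zero in $\{1\leq r\leq2\}$. Cut off $a$ in the same region. For $t\leq t_2$, let $u=e^{-\phi}$ be the bounded solution of
\[
-D_tu=\Delta u-au,\qquad u(t_2)=1.
\]
Thus $\Box^*u=\bar R_ou$ on $\{r\leq1\}$, and $\phi$ has Gaussian decay at infinity. Since $a\geq-C$, we have $u\leq C$. Comparison with $b$, as in \eqref{eq:barrier}, gives $u\geq1/C$ on $\{r\geq5\rho\}$. Put
\[
y(t)=\int_t^{t_2}\!\!\int_{r\leq2}|k|^2u\,dg\,dt'+\mu.
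\]

\begin{Lemma}\label{lem:u}
For $t\in[-1,t_2]$,
\[
\|1-u(t)\|^2_{L^4(r\geq5\rho)}+\int|\nabla\phi|^2u\,dg_t+\int_t^{t_2}\!\!\int\big(|\nabla^2\phi|^2+|\nabla\phi|^4\big)u\,dg\,dt'\leq Cy(t).
\]
\end{Lemma}

\begin{proof}
Since $-D_t\phi=\Delta\phi-|\nabla\phi|^2+a$, the Bochner formula gives
\[
\frac d{dt}\int|\nabla\phi|^2u=\int\Big(2|\nabla^2\phi|^2+4Rc(\nabla\phi,\nabla\phi)+2a(\Delta\phi-|\nabla\phi|^2)+O(1)|\nabla\phi|^2\Big)u.
\]
Integration by parts gives $\int|\nabla\phi|^4u\leq16\int|\nabla^2\phi|^2u$. Also $|Rc|\leq|k|+C$ and $|a|\leq C(|k|+\omega)$. By Young's inequality, the right-hand side above is at least
\[
\int|\nabla^2\phi|^2u-C\int_{r\leq2}|k|^2u-C\mu-C\int|\nabla\phi|^2u.
\]
Integrating backward from $t_2$ bounds the last two terms in the statement. The first is bounded by the Sobolev inequality on $\{r\geq5\rho\}$.
\end{proof}

We record two identities. Let $\epsilon_o\leq C\delta$ be the norm of $g_o-g_E$ on the box. By \eqref{eq:caloric}, $\Box R=2|Rc|^2$ and the same equation for $g_o$,
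\[
\Box a=2|k|^2+\chi\Xi+O(\epsilon_o)\,\omega(|k|+\omega).
\]
Here $\Xi$ is a linear algebraic expression in $k$ and $h$, whose coefficients are smooth on $P$ and of size $C\epsilon_o$. Let $\psi$ be an invariant function supported in $\{r<1,\ t>-1\}$, and let $\|\psi\|_t$ be its parabolic $C^4$ norm at time $t$. Since $\partial\psi=O(r)$,
\[
\Box^*(\bar\psi u)=u\big(\chi\Box_o^*\psi+\|\psi\|_t\,O(\omega+r|\nabla\phi|\,1_{r\geq5\rho})\big).
\]
Testing the equation for $a$ with $\bar\psi u$ therefore gives
\begin{equation}\label{eq:test}
2\iint_{t\leq t_2}\bar\psi|k|^2u\,dg\,dt=\int a\bar\psi\,dg_{t_2}+\iint_{t\leq t_2}\chi\big(a\,\Box_o^*\psi-\psi\Xi\big)dg_o\,dt+\int^{t_2}\|\psi\|_t\,O(E_1+E_2)\,dt,
\end{equation}
where
\[
E_1=\int\big(|a|+\epsilon_o(|k|+\omega)\big)\omega u\,dg,\qquad E_2=\int_{5\rho\leq r\leq1}(|k|+\omega)\big(|1-u|+r|\nabla\phi|\big)dg.
\]
Split $E_2$ at a radius $s\in(0,1)$, and use $|k|\leq C_s\rho^{5/2}$ outside this radius. H\"older's inequality and Lemma \ref{lem:u} give
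\begin{equation}\label{eq:E2}
E_2\leq\Big(Cs\|k\|_{L^2(5\rho\leq r\leq1)}+Cs\mu^{1/2}+C_s\rho^{5/2}\Big)y(t)^{1/2}.
\end{equation}

The second identity expresses the evolution of volume. Put
\[
\mathcal V(\psi)=\iint\bar\psi\,dg\,dt-\iint\psi\,dg_o\,dt=\frac12\iint\psi\tr h\,dg_o\,dt+O(\mu)\|\psi\|_{C^0}.
\]
Let $\psi=\eta(t)\zeta(r)$ have compact support in $\{r<1\}\cap P$, with $\zeta=1$ near the origin. For both flows, $\iint R\psi=\iint D_t\psi$. Subtracting,
\begin{equation}\label{eq:volume}
\iint a\psi\,dg\,dt+\mathcal V(R_o\psi)=\mathcal V(\eta'\zeta)-\iint\eta\,\big(W\,dg-W_o\,dg_o\big)\cdot\partial\zeta\,dt.
\end{equation}

\subsection{The Sharp Bound}

\begin{Proposition}\label{prop:sharp}
In every maximal box, and for all $\psi$ with compact support in $P$,
\[
\Big|\iint\langle h,\psi\rangle\Big|\leq C\mu\|\psi\|_{C^{20}},\qquad\iint_{P\cap\{r\geq5\rho\}}|k|^2\leq C\mu.
\]
Moreover, $t_2$ can be chosen so that $y(-\frac12)\leq C\mu$.
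\end{Proposition}

\begin{proof}
Let $\mathfrak h$ and $\mathfrak k$ be the best constants in the two inequalities, taken over all maximal boxes. They are finite for each $i$. In regions where $\ell/\rho$ is bounded, all the estimates below hold trivially. In each maximal box, $\mathcal E\leq C\mu(1+\mathfrak k^{1/2})$.

Given $\psi$, which we may take to be invariant, solve $D\cP_o^*\kappa=\psi$ backward in time, with zero data on the lateral boundary and at the final time. Then $\iint\langle h,\psi\rangle=\iint\langle T,\kappa\rangle$. By Lemma \ref{lem:linear}, $\kappa$ decays like $e^{-20|\varsigma-\varsigma_0|}$ at scale $\ell$, where $\varsigma_0$ corresponds to the center of the box. Decompose $\kappa$ by a partition of unity. We apply Lemma \ref{lem:bianchi} to the pieces near $\{r=0\}$, and the bound $T=O(\omega^2\sigma^{-2})$ to the others. Summing gives
\begin{equation}\label{eq:h}
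\mathfrak h\leq C(1+\mathfrak k^{1/2}).
\end{equation}
By Lemma \ref{lem:bianchi}, $\chi k$ is therefore bounded as a distribution by $C\mu(1+\mathfrak k^{1/2})$. So are $\chi\Xi$ and $\chi a$, since on the support of $\chi$ the function $a$ is linear in $k$ and $h$ up to $O(\omega|k|+\omega^2)$.

Now use \eqref{eq:test} with $\psi=\eta(t)\zeta(r)$. Here $\zeta=1$ on $\{r\leq\frac12\}$, and $\eta$ is non-decreasing, vanishes near $t=-1$, and equals one for $t\geq-\frac12$. We can arrange that $\|\psi\|_t\leq C\eta^{1/2}$. Since $\zeta$ is constant near the core, no second time derivative of $\psi$ enters the error terms, and we may replace $\|\psi\|_t$ by $C(\eta+\eta')$. Let $J=\iint_{t\leq t_2}\eta\zeta|k|^2u+\mu$.

By Cauchy--Schwarz, the $E_1$ term is at most $C(\mu J)^{1/2}$. The region $\{r\geq\frac12\}$ contributes $O(\rho^5)$ to $y$, and $\eta$ is monotone, so $\int(\eta+\eta')y\,dt\leq CJ$. By \eqref{eq:E2}, the $E_2$ term is at most $(Cs^2\mathfrak k+C_s)^{1/2}(\mu J)^{1/2}$. We absorb both terms into the left-hand side of \eqref{eq:test}.

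Next we average over $t_2\in[1,\frac32]$ with a smooth weight. The second term on the right of \eqref{eq:test} becomes a pairing with smooth compactly supported functions, so it is at most $C\mu(1+\mathfrak k^{1/2})$. By \eqref{eq:volume} and \eqref{eq:h}, the first term has the same bound. So for some $t_2$,
\[
J\leq\mu\big(C_s+C\mathfrak k^{1/2}+Cs^2\mathfrak k\big).
\]
We have $u\geq1/C$ on $\{r\geq5\rho\}$, and the region $\{r\geq\frac14\}$ contributes only $O(\rho^5)$. Covering $P$ by boundedly many shorter time intervals, we get $\mathfrak k\leq C_s+C\mathfrak k^{1/2}+Cs^2\mathfrak k$. Choosing $s$ small gives $\mathfrak k\leq C$, and the other bounds follow.
\end{proof}

\section{Proof of Theorem \ref{thm:convex}}\label{sec:convex}

Fix a time in $(-1,1)$, and work in the maximal box about it, with $t_2$ as in Proposition \ref{prop:sharp}. Then $\rho\to0$ and $\epsilon_o\to0$. All time integrals in this section are over compact subintervals of $(-\frac12,\frac12)$.

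\subsection{Bubbles}
Let $t_i$ be a sequence of such times, and rescale by $\rho^{-1}$ about time $t_i$. The metrics $\hat g$ subconverge on $\{r\geq5\}\times\R$ to metrics which are $g_E+O(r^{-5/2})$. They are Ricci-flat, because the bound of Proposition \ref{prop:sharp} becomes $\iint|Rc|^2\leq C\rho^2$ in the new units.

For a base point $x$ in this region, $2\iint|Rc|^2d\nu_x\,dt\leq R(x)-\inf R\to0$. We apply (F3) at later and later base points, and obtain a static limit on an ALE orbifold $\B$. Points converging to an orbifold singularity of $\B$ are flat at all small scales, for the local group. So by Lemma \ref{lem:core} we have the following.
\begin{enumerate}
\item[($*$)] For each $\Lambda$, the set $\{r\leq\Lambda\rho\}$ is the union of a region converging smoothly to a compact subset of the regular part of $\B$, and a set whose volume is an arbitrarily small multiple of $\mu$.
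\end{enumerate}

\begin{Lemma}\label{lem:noconc}
For each fixed $\Lambda\geq10$, we have $\iint_{r\leq\Lambda\rho}|a|\,dg\,dt=o(\mu)$. Consequently $\iint|a|\omega\,dg\,dt=o(\mu)$.
\end{Lemma}

\begin{proof}
The second statement follows from the first, since $\iint_{r\geq\Lambda\rho}|a|\omega\leq C\Lambda^{-1/2}\mu$. We prove the first in three steps.

\emph{Step 1: $\iint_{r\leq\Lambda\rho}(1-u)^2=o(\mu)$.} In any bubble limit, $u$ subconverges on the regular part to a solution of the backward heat equation. By Lemma \ref{lem:u}, this solution equals one on $\{r\geq5\}$. It is analytic in space, so it equals one everywhere. The claim follows from ($*$) and $u\leq C$.

\emph{Step 2: $\iint_{r\leq\Lambda\rho}|a|u=o(\mu)$.} Suppose not. Consider the function $\mu^{-1}\int_{r\leq\Lambda\rho}|a|u$ of time, averaged over intervals of length $\rho^2$. It is bounded in $L^2(dt)$, so it is at least some $c>0$ on a set of measure at least $c$. By the Hardy--Littlewood inequality, this set contains a time $t_i$ such that
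\[
\int_{|t-t_i|\leq\tau\rho^2}\int_{r\leq1}(|k|^2+\omega^2)u\leq C_c\,\tau\rho^2\mu
\]
for all $\tau$ for which the interval lies in $(-\frac12,\frac12)$.

Pass to the bubble limit at $t_i$, rescaling the metric but not the function $a$. On compact subsets of the regular part, $a$ is bounded in $L^2$, and $\Box a=\rho^2O(|k|^2+1)\to0$ in $L^1$. So $a$ subconverges in $L^1_{\rm loc}$ to a caloric function $a_\infty$ with $\int_{-\tau}^\tau\int_\B a_\infty^2\leq C\tau$. By ($*$) and Cauchy--Schwarz, $a_\infty\neq0$. On the other hand, $a_\infty$ extends across the orbifold points, since in dimension four there are cutoffs near a point whose Laplacians tend to zero in $L^2$. The mean value inequality on $\B$ then gives $a_\infty^2\leq C\tau^{-2}$ for all large $\tau$, a contradiction.

\emph{Step 3: removing the weight.} Let $\eta(t)\geq0$ be a time cutoff, and let $\zeta$ be a cutoff which is $1$ for $r\leq\Lambda\rho$ and $0$ for $r\geq2\Lambda\rho$. Since $a\geq-o(1)$, Step 2 reduces the lemma to showing $\iint\eta\zeta a(1-u)=o(\mu)$. The function $F=1-(1+\phi)u$ satisfies $0\leq F\leq C(1-u)^2$ and
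\[
\Box^*F=a(1-u)-|\nabla\phi|^2u+\bar R_oF.
\]
Therefore
\begin{equation}\label{eq:F}
\Big|\iint\eta\zeta a(1-u)\Big|\leq\iint\eta\zeta|\nabla\phi|^2u+C\iint_{r\leq2\Lambda\rho}(1-u)^2+C\rho^{-2}\iint_{\Lambda\rho\leq r\leq2\Lambda\rho}(1-u)^2.
\end{equation}
The second term is $o(\mu)$ by Step 1. By Lemma \ref{lem:u}, $1-u$ has norm at most $C\mu^{1/2}$ in $L^2_tW^{1,4}_x(5\rho\leq r\leq1)$, and hence in $L^2_tL^8_x$. So the third term is at most $C\rho\mu$. For the first, put $\varphi=1-\sqrt u$. Then
\[
\tfrac14\int\zeta|\nabla\phi|^2u=\int\zeta|\nabla\varphi|^2=-\int\zeta\varphi\Delta\varphi+\tfrac12\int\varphi^2\Delta\zeta.
\]
Lemma \ref{lem:u} gives $\iint|\Delta\varphi|^2\leq C\mu$. So the first term of \eqref{eq:F} is also $o(\mu)$, by the bounds for the other two.
\end{proof}

\subsection{Convexity}
By Proposition \ref{prop:sharp} and Lemma \ref{lem:bianchi}, after passing to a subsequence,
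\[
h/\mu\to\mathsf h,\qquad\chi k/\mu\to\mathsf k,\qquad\chi a/\mu\to\mathsf a
\]
as distributions on $\C\times\R$ in the box. Away from $\{r=0\}$ we have $T=O(\rho^5)$, so there the convergence holds with many derivatives. There, with $\mathsf W=\lim(W-W_o)/\mu$,
\begin{equation}\label{eq:lin}
\partial_t\mathsf h=-2\mathsf k+L_{\mathsf W}g_E,\qquad\partial_t\mathsf k=\Delta\mathsf k,\qquad\tr\mathsf k=\mathsf a,\qquad\dv\mathsf k=\tfrac12\nabla\mathsf a.
\end{equation}

Apply \eqref{eq:test} to a function $\psi$ with compact support in $\{r<1,\ |t|<\frac12\}$. The term with $\Xi$ is $o(\mu)$ because $\epsilon_o\to0$. The $E_1$ term is $o(\mu)$ by Lemma \ref{lem:noconc}, and the $E_2$ term is $o(\mu)$ by \eqref{eq:E2}. Hence $(\partial_t-\Delta)\mathsf a\geq0$. By \eqref{eq:lin}, it follows that
\begin{equation}\label{eq:q}
(\partial_t-\Delta)\mathsf a=q\otimes\delta_0
\end{equation}
for a nonnegative measure $q$ in time.

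Fix a radial cutoff $\zeta$, equal to one near the origin and supported in $\{r<1\}$. Define
\[
\mathcal A(t)=\int\zeta\,dg-\int\zeta\big(1+\tfrac12\tr h\big)dg_o-\tfrac1{12}\int r^2\zeta\,\big(DR_o(h)-\chi a\big)dg_o,\qquad m_i=-12\mathcal A/\mu.
\]
The terms linear in $h$ cancel. So $\mathcal A$ is the volume of the core plus the integral over $\C$ of a function bounded by $C\omega^2$, and thus $|m_i|\leq C$.

In a bubble limit at times $t_i$, we use ($*$), dominated convergence, and the fact that $\B$ is scalar-flat. On flat space, the adjoint of $DR$ is $\nabla^2-g_E\Delta$. So $\mathcal A(t_i)/\mu$ converges to the limit in Lemma \ref{lem:BH}, that is,
\[
m_i(t_i)\to m(\B).
\]
In particular $m(\B)\leq C$. The functions $m_i$ defined in overlapping boxes agree up to $o(1)$, so they may be regarded as defined on $(-1,1)$.

Let $\mathsf A$ be a weak limit of $\mathcal A/\mu$. Let $\mathsf v$ be the limit of $\mu^{-1}(\int\zeta\,dg-\int\zeta\,dg_o)$, as a distribution in time. Writing $\langle\cdot,\cdot\rangle$ for the spatial pairing, we have
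\[
\mathsf A=\mathsf v-\langle\mathsf h,\kappa_\zeta\rangle+\tfrac1{12}\langle\mathsf a,r^2\zeta\rangle.
\]
By Lemma \ref{lem:noconc}, the limit of \eqref{eq:volume} is $\mathsf v'=-\langle\mathsf a,\zeta\rangle-\langle\mathsf W,\nabla\zeta\rangle$. By \eqref{eq:lin} and $\dv\kappa_\zeta=\frac12\nabla\zeta$, we have $\langle\mathsf h,\kappa_\zeta\rangle'=-2\langle\mathsf k,\kappa_\zeta\rangle-\langle\mathsf W,\nabla\zeta\rangle$. Put $G=\Delta(r^2\zeta)$, which equals $8$ near the origin. Using \eqref{eq:q}, we get
\[
\mathsf A'=-\langle\mathsf a,\zeta\rangle+2\langle\mathsf k,\kappa_\zeta\rangle+\tfrac1{12}\langle\mathsf a,G\rangle.
\]
Now $\Delta\kappa_\zeta=\frac12(\Delta\zeta)g_E+\frac1{12}(\nabla^2-g_E\Delta)G$. The Bianchi identity in \eqref{eq:lin} gives $\langle\mathsf k,\nabla^2G\rangle=\frac12\langle\mathsf a,\Delta G\rangle$. Differentiating once more,
\[
\mathsf A''=-\big(\langle\mathsf a,\Delta\zeta\rangle+q\big)+\big(\langle\mathsf a,\Delta\zeta\rangle-\tfrac1{12}\langle\mathsf a,\Delta G\rangle\big)+\tfrac1{12}\big(\langle\mathsf a,\Delta G\rangle+8q\big)=-\tfrac13q.
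\]
So every weak limit $m$ of $(m_i)$ satisfies $m''=4q\geq0$.

\subsection{The Case $m\equiv0$}
Since $m(\B)\geq0$ for all bubbles, $m_i\geq-o(1)$. So if $m_i$ tends weakly to zero, then it tends to zero in $L^1_{\rm loc}$. Given $t_i$, we can choose $t_i'$ with $|t_i'-t_i|\to0$ and $m_i(t_i')\to0$. The bubble at $t_i'$ is then flat, and we must show the same at $t_i$. Let
\[
\xi(t)=\sup_{10\rho\leq r\leq30\rho}\big(|Rc|+\rho|\nabla Rc|+\rho^2|\nabla^2Rc|\big).
\]
Parabolic estimates at scale $\rho$ and Proposition \ref{prop:sharp} give $\int\xi^2dt\leq C\rho^{-4}\mu=C$. Hence $\int_{t_i}^{t_i'}\xi\,dt\to0$.

Fix a sphere $\{r=r_0\}$ with $r_0\in[19\rho,21\rho]$, at time $t_i$. Let $\Phi_t$ be the transport along world-lines, lifted to $\R^4$. As long as the image of the sphere lies in $\{10\rho\leq r\leq30\rho\}$, the tensor $\Phi_t^*g_t-g_{t_i}$ is $o(1)$ in the scale-invariant $C^2$ norm along the sphere. Both metrics are $C\delta$-close to $g_E$. So along the sphere, $\partial\Phi_t$ is $C\delta$-close to orthogonal and $|\partial^2\Phi_t|\leq C\delta/\rho$. Thus $\Phi_t$ is $C\delta\rho$-close there to an affine isometry. By equivariance, the translation part of this isometry is at most $C\delta\rho$. The sphere therefore stays in $\{15\rho\leq r\leq25\rho\}$ until time $t_i'$.

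It follows that $\rho^2|Rm|\to0$ on $\{19\rho\leq r\leq21\rho\}$ at time $t_i$. So the bubble at $t_i$ is flat on an open set, and hence equals $\C$. This completes the proof of Theorem \ref{thm:convex}. \qed

\section{Orbifold Structure of the Singular Set}\label{sec:structure}

Let $z$ be a flat point of type $\Gamma$, so that $\N_z(0)=\N_\Gamma$. For each $\epsilon$, the point $z$ is $(\epsilon,s_0)$-flat for some $s_0$, and all nearby points are $(2\epsilon,s_0)$-flat. By Lemma \ref{lem:neck}, all nearby flat points of type $\Gamma$, including $z$ itself, are $(\Psi(2\epsilon),s)$-flat for every $s\leq s_0$. This proves Theorem \ref{thm:main}(1).

Now let $p_i\neq q_i$ be flat points of type $\Gamma$ converging to $z$, with $\ft(p_i)\leq\ft(q_i)$. By Lemma \ref{lem:core}(2), for large $i$ their times differ. After rescaling so that $\ft(p_i)=0$ and $\ft(q_i)=1$, their distance is bounded by a constant. In these units, $p_i$ and $q_i$ are $(o(1),s)$-flat for all $s\leq s_i$, where $s_i\to\infty$. Fix $A_0$ much larger than the constants in Lemma \ref{lem:core}.

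\begin{Proposition}\label{prop:twopoints}
For large $i$, every flat point of type $\Gamma$ in $B^*(q_i,A_0)$ whose time lies in $(0,1)$ is an orbifold point.
\end{Proposition}

\begin{proof}
We drop the index $i$. For $t\in(-1,1)$, define the size of the bubble by
\[
\varrho(t)=\inf\big\{s>0:\N_x(s^2)\leq\N_\Gamma+\delta_0\text{ for some }x\in Z_t\cap B^*(q,A_0)\big\}.
\]
The flatness of $q$ and $p$ at all scales gives $\gamma\to0$ such that
\begin{equation}\label{eq:ends}
\varrho(t)\leq\gamma\sqrt{1-t}\quad\text{for }t<1,\qquad\varrho(t)\leq\gamma\sqrt{|t|}\quad\text{for }t\leq0.
\end{equation}

Every point of $B^*(q,A_0)$ is $(o(1),s)$-flat for some $s\to\infty$. So Lemma \ref{lem:neck} applies to the points $x$ in the definition of $\varrho$. Suppose $\varrho<\rho$ on a compact interval $J$, and choose such a point $x_t$, with $s=\rho$, for each $t\in J$. By Lemmas \ref{lem:neck} and \ref{lem:core}(2), $d^*(x_t,x_{t'})\leq C(|t-t'|^{1/2}+\rho)$. We pass to closed flows sufficiently close to $Z$, and rescale $J$ to $[-1,1]$. If $\rho^2/|J|\to0$, we obtain a neck sequence with a fixed modulus. We can choose the closed flows so close to $Z$ that their bubbles are also the blow-ups of $Z$.

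\emph{Step 1: $\varrho=0$ on $(0,1)$ for large $i$.} For dyadic $d\leq\frac12$ put
\[
w_d(t)=\big((t+2d)(1-t)\big)^{1/8},\qquad\lambda(d)=\sup_{-d\leq t<1}\varrho(t)/w_d(t).
\]
We claim that for large $i$,
\begin{equation}\label{eq:claim}
\lambda(d)\leq\gamma^{1/2}d^{3/8}\qquad\text{for all dyadic }d\leq\tfrac12.
\end{equation}
Letting $d\to0$ then proves Step 1.

By \eqref{eq:ends}, the claim holds for $d=\frac12$. Suppose it fails for infinitely many $i$, and let $d$ be the largest value for which it fails. Since $\lambda(d)\leq2\lambda(2d)$,
\[
\gamma^{1/2}d^{3/8}<\lambda(d)\leq4\gamma^{1/2}d^{3/8}.
\]
Choose $t_i$ with $\rho_i:=\varrho(t_i)\geq\frac12\lambda(d)w_d(t_i)$. By \eqref{eq:ends}, $\varrho=o(\lambda(d)w_d)$ on $[-d,0]$, so $t_i>0$. Let $L=\min(t_i+2d,1-t_i)$. Then $\rho_i^2/L\to0$. When $L=t_i+2d$ this follows from the upper bound on $\lambda(d)$, and when $L=1-t_i$ it follows from \eqref{eq:ends}.

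Translate $t_i$ to zero and rescale time by $L^{-1}$. The intervals $(-d,1)$ subconverge to an open interval $I\ni0$ with at least one finite endpoint. The functions $w_d/w_d(t_i)$ subconverge to a function $w_\infty$ on $I$, and $\varrho\leq2\rho_iw_d/w_d(t_i)$. Apply Theorem \ref{thm:convex} on compact subintervals of $I$, measuring $m$ in units of $\rho_i^4$. Since $m(\B)$ is intrinsic and scales like a volume, the weak limits agree on overlaps. We obtain a convex function $m$ on $I$ with
\[
0\leq m\leq Cw_\infty^4,
\]
which vanishes on any open interval where $\varrho=o(\rho_i)$.

At an infinite end of $I$, $w_\infty^4$ grows like $|t|^{1/2}$. At a finite right end, $w_\infty\to0$. At a finite left end there are two cases. If $d/L\to0$, then $w_\infty\to0$. Otherwise $m$ vanishes on the limit of the intervals $(-d,0)$. So $m$ tends to zero at each finite end and is sublinear at each infinite end. By convexity, $m\equiv0$.

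By the last part of Theorem \ref{thm:convex}, the blow-up at time $t_i$ and scale $\rho_i$ is the flat cone. Points of $Z_{t_i}$ close to its vertex then satisfy $\N_x(\rho_i^2/4)\leq\N_\Gamma+\delta_0$. They lie in $B^*(q,A_0)$, since by Lemma \ref{lem:core}(2) the centers lie well inside this ball. This contradicts the definition of $\varrho(t_i)$, and proves \eqref{eq:claim}.

\emph{Step 2: the orbifold chart.} Fix a large $i$, and let $x$ be a point as in the statement. Choose a compact interval $J\subset(0,1)$ centered at $\ft(x)$, and use $x$ as the center at that time. By Step 1 and Lemma \ref{lem:neck}, we obtain $(\epsilon,\rho_j)$-necks converging to $Z$, with $\rho_j\to0$ and with $\epsilon$ as required by Proposition \ref{prop:model}.

The metrics $g_o$ subconverge to a $\Gamma$-invariant solution of $\cP(g_o)=0$ on $\{r<\ell\}$, which is smooth by interior regularity. By Proposition \ref{prop:model}(3), $h\to0$ away from $\{r=0\}$. So the charts subconverge to an embedding of $\{0<r<\ell\}$ into the regular part of $Z$, which pulls the flow back to $g_o$.

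By Lemma \ref{lem:core}(1), the inner side of the sphere $\{r=s\}$ has $d^*$-diameter at most $Cs$, and the centers lie within $Cs$ of it. Together with the bound on $d^*(x_t,x_{t'})$, this shows that the embedding extends continuously and injectively across $\{r=0\}$, with $x$ on the image of this line. It also shows that every limit of points inside the spheres lies in the image. By the last assertion of Lemma \ref{lem:core}(1), the image is a neighborhood of $x$.

Finally, the DeTurck vector field of $g_o$ is smooth and invariant, so it vanishes on $\{r=0\}$. Integrating it turns $g_o$ into a smooth $\Gamma$-invariant Ricci flow. Thus $x$ is an orbifold point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertion (1) was proved above. Suppose (2) fails. Then there are flat points $z_i\neq z$ of type $\Gamma$ with $z_i\to z$, none of which is an orbifold point. For large $i$ we have $\ft(z_i)\neq\ft(z)$. After passing to a subsequence, the $z_i$ are all later than $z$ or all earlier. Apply Proposition \ref{prop:twopoints} with $\{p_i,q_i\}=\{z,z_i\}$. For a fixed large $i$ and $j\gg i$, the point $z_j$ satisfies its hypotheses. So $z_j$ is an orbifold point, a contradiction. This proves (2).

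A discrete subset of a separable metric space is countable, and there are countably many conjugacy classes of groups $\Gamma$. So $\mathcal S_{\rm ess}$ contains only countably many flat points. By (F4), all but countably many of its other points are cylindrical.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main} and (F4), $\ft(\mathcal S_{\rm ess})$ has measure zero. For any other time $t$, the slice $Z_t$ lies in the open set of orbifold points. If $Z'$ is compact, then so is $\ft(Z'\cap\mathcal S_{\rm ess})$. Under a uniform scalar curvature bound every tangent flow is scalar-flat, so there are no cylindrical points.
\end{proof}

\end{document}
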